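\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\def\h{\hat{h}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\A{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\NN{{\mathcal N}}
\def\n{{\mathfrak n}}
\def\eps{\varepsilon}
\def\lsim{\lessapprox}
\def\gsim{\gtrapprox}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[A Lehmer-Type Bound for Abelian Varieties]{A Lehmer-Type Height Bound for \\ Abelian Varieties Over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $A$ be an abelian variety over the function field of a curve in characteristic zero. We prove that the canonical height of a point of degree $D$ is either zero or at least $c(A)D^{-2}$. This was known for elliptic curves, and Looper-Silverman had obtained it conditionally for certain abelian surfaces. When $A$ has no non-isotrivial elliptic factor, the exponent $2$ can be replaced by $7/4+\eps$.
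\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the function field of a curve over an algebraically closed field of characteristic zero, and let $A/K$ be an abelian variety of dimension $g$. Write $\h$ for the N\'eron-Tate height on $A(\bar K)$ attached to a symmetric ample line bundle. Lehmer's problem asks how small a non-zero value $\h(P)$ can be in terms of the degree $D=[K(P):K]$. One expects a lower bound $c/D$, and for geometrically simple $A$ the analogue of a conjecture of David-Hindry \cite{DH} predicts $cD^{-1/g}$. Over number fields, Masser \cite{Masser} proved a general bound whose exponent grows linearly with $g$. For elliptic curves, Hindry-Silverman \cite{HS} reached the exponent $2$ by averaging local heights at the places of bad reduction; an explicit version over function fields is given in \cite{Silverman}.

Looper-Silverman \cite{LS} took up the problem of obtaining the exponent $2$ in higher dimension. They treated principally polarized abelian surfaces over $K$ whose bad fibers are totally degenerate. Their bound is conditional on an unproved estimate for an average of local intersection numbers, and the unconditional statement was left open, both for surfaces and for $g\geq3$. We prove it for all abelian varieties over $K$.

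\begin{thm}\label{main}
Let $A/K$ be an abelian variety. There is a constant $c>0$ such that every $P\in A(\bar K)$ of degree $D$ with $\h(P)\neq0$ satisfies
\begin{equation}\label{two}
\h(P)\geq cD^{-2}.
\end{equation}
If $A_{\bar K}$ has no non-isotrivial elliptic curve as an isogeny factor, then for every $\eps>0$ there is a constant $c_\eps>0$ such that these points satisfy
\begin{equation}\label{sevenfourths}
\h(P)\geq c_\eps D^{-7/4-\eps}.
\end{equation}
\end{thm}

The exponents do not depend on $g$, and nothing is assumed about the reduction, the endomorphisms, or the size of the monodromy group of $A$. On the other hand, Theorem~\ref{main} falls short of the conjectured exponent, and we do not compute the constants. The proof is complex analytic, and it does not apply to number fields or in positive characteristic.

The same argument goes further when $A$ has a fiber which degenerates as little as possible.

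\begin{thm}\label{rankone}
Let $A/K$ be geometrically simple of dimension $g\geq2$, and suppose that it has semistable reduction of toric rank one at some place. For every $\eps>0$ there is a constant $c_\eps>0$ such that
\begin{equation}
\h(P)\geq c_\eps D^{-6/(2g+1)-\eps}
\end{equation}
for all $P\in A(\bar K)$ of degree $D$ with $\h(P)\neq0$. In particular, Lehmer's bound $\h(P)\geq c/D$ holds for such $A$ when $g\geq3$.
\end{thm}

\medskip

We outline the proof. Over $\C$, the conjugates of $P$ specialize to $D$ points of a real torus $\R^{2g}/\Z^{2g}$. Cantat-Gao-Habegger-Xie \cite{CGHX} exploited the fact that height zero makes such a configuration invariant under monodromy. When $\h(P)=\eta^2$ is small, it is invariant up to errors of about $\eta$. The monodromy $1+N$ at a bad place is unipotent, and we show that its first $J$ powers cause errors of only about $J\eta$. The configuration is therefore close to a union of cosets of finite cyclic groups, in several different ways.

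If many distinct groups occur, we bound $D$ from below by counting close pairs, as in C\'ordoba's argument for the Kakeya problem \cite{Cordoba}. If few occur, we show that many conjugates lie close to torsion points. This dichotomy is similar in spirit to that of Bourgain-Furman-Lindenstrauss-Mozes \cite{BFLM}, although we do not use their theorem. To finish the second case we need to tell $P$ apart from an actual torsion point. This is done by Lemma~\ref{nogap}, which uses the positivity of the Hodge bundle to show that a non-zero multiple of $P$ of small height has few conjugates near the origin.

\section{Abelian Varieties over Function Fields}\label{setup}

Until the deduction of the theorems at the end of $\S$\ref{degree}, we take $K=\C(B)$ for a smooth projective curve $B$. We assume that $A$ is geometrically simple, principally polarized and semistable, of dimension $g\geq2$, with a bad place $b_0$ of toric rank $r\geq1$. Let $\A\to B$ be the semiabelian model, and let $B^\circ$ be the locus of good reduction. Implied constants may depend on $A$, on $\eps$, and on fixed auxiliary choices, but never on a point of $A(\bar K)$.

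For $t\in B^\circ$ we have $\A_t=V_{t,\R}/V_t$, where $V_t=H_1(\A_t,\Z)$. The polarization gives a norm $\|\cdot\|_t$ on $V_{t,\R}=\Lie\A_t$, the Hodge norm. By a {\em disc} we mean a relatively compact coordinate disc in $B^\circ$. Over a disc we identify all $V_t$ with a single lattice $V$, and all fibers with $\T=V_\R/V$. We write $|\cdot|$ both for a fixed Euclidean norm on $V_\R$ and for the distance to $0$ in $\T$.

A point $R\in A(\bar K)$ defines a connected branched cover of $B$ of degree $[K(R):K]$. Away from the branch points, its local {\em sheets} are holomorphic sections of $\A$. Each sheet is given by a smooth map $\beta$ to $\T$, its Betti coordinate. We write $\avg$ for the average over the sheets, and $\Pr_t$ for the proportion of sheets over $t$ with a given property. In a local coordinate $X+iY$ on $B$, holomorphy implies that the derivative of $\beta$ has the same Hodge norm $\|\dot\beta\|$ in every unit direction. Up to a constant factor, $\|\dot\beta\|^2dX\,dY$ is the pullback of the Betti form. The canonical height is the integral of that form (\cite{GV}, Thm.~B; cf.\ also \cite{CGHX}), so that
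\begin{equation}\label{energy}
\int_{B^\circ}\avg\|\dot\beta\|^2\,dX\,dY\ll\h(R).
\end{equation}

Near a bad place, say of toric rank $r$, we use the usual form of the period matrix (cf.\ \cite{FC}). Take a local parameter $t=e^{2\pi i\tau}$, with $\tau=X+iY$, scaled so that $Y\geq1$ describes a small punctured disc. Then $\A_t=\C^g/(\Z^g+\Omega\Z^g)$ with
\begin{equation}\label{period}
\Omega=\begin{pmatrix}M\tau&0\\0&0\end{pmatrix}+\Omega_0(t).
\end{equation}
Here $M$ is a positive definite integral $r\times r$ matrix, $\Omega_0$ is holomorphic at $t=0$, and the lower right block of $\im\Omega_0(0)$ is positive definite. The coordinates $\zeta_1,\dots,\zeta_g$ of $\C^g$ trivialize $\Lie\A$ across $t=0$.

Write $\zeta=a+\Omega b$ with $v=(a,b)\in\R^{2g}$, and use one prime for the first $r$ coordinates and two primes for the others. Then
\begin{equation}\label{hodgenorm}
\|v\|_\tau^2\asymp \frac{|\zeta'|^2}{Y}+|\zeta''|^2\asymp\frac{|a'+XMb'|^2}{Y}+|a''|^2+|b''|^2+Y|b'|^2.
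\end{equation}
The local monodromy is $1+N$, where $N(a,b)=((Mb',0),0)$. Thus $N^2=0$, $N$ has rank $r$, and for $0\leq X\leq2$ we have
\begin{equation}\label{compare}
|Nv|\ll Y^{-1/2}\|v\|_\tau,\qquad Y^{-1/2}\|v\|_\tau\ll|v|\ll Y^{1/2}\|v\|_\tau.
\end{equation}

From now on $N$ refers to the place $b_0$. A {\em conjugate} of $N$ over a disc is the endomorphism of $V$ obtained by transporting $N$ there along some path. We fix one disc $\Delta_0$ outside all the regions $Y\geq1$.

\section{Some Preliminary Lemmas}

Let $\Gamma\subset GL(V)$ be the monodromy group and $G$ the identity component of its Zariski closure. Let $\n$ be the $\Q$-span of the elements $\gamma N\gamma^{-1}$ with $\gamma\in\Gamma\cap G$. Put
\begin{equation*}
m=2\ \text{ if } r\geq2,\qquad m=2g\ \text{ if } r=1.
\end{equation*}
The first lemma collects some consequences of standard Hodge theory.

\begin{lem}\label{monodromy}
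The $\n$-module $V_\Q$ is irreducible, and the dual of the vector bundle $\Lie\A$ is ample. Moreover, there is a family $(N_c)_{c\in\CC}$ of $m+\dim\n$ conjugates of $N$ over $\Delta_0$, with images $W_c\subset V_\R$, such that:
\begin{enumerate}
\item[(i)] $N_{c'}$ maps $W_c$ isomorphically onto $W_{c'}$ whenever $c\neq c'$;
\item[(ii)] the sum of any $m$ of the spaces $W_c$ is direct;
\item[(iii)] any $\dim\n$ of the $N_c$ span $\n$.
\end{enumerate}
\end{lem}

\begin{proof}
We work at a very general $t$, so that $\A_t$ is simple. The group $G$ is semisimple \cite{Deligne} and is normalized by the Mumford-Tate group \cite{Andre}. As $\n$ is an ideal of $\Lie G$, it is semisimple, and both $\n$ and its commutant ${\mathcal E}$ are sub-Hodge structures of $\End V_\Q$. The vectors killed by $\n$ form a proper sub-Hodge structure of $V_\Q$, which must be zero.

The sum of the simple ideals of $\n_\C$ of pure type $(0,0)$ is defined over $\R$, and its real points are skew-Hermitian. So the real nilpotent elements spanning $\n$ project to zero in it, and this sum vanishes. Thus $\n^{-1,1}$ generates $\n_\C$ as an ideal. If $f\in{\mathcal E}^{-1,1}$, then $\n^{-1,1}f=0$ by type. Hence $\n$ kills the submodule $fV_\C$, and $f=0$. Therefore ${\mathcal E}$ lies in the division algebra $\End(\A_t)\otimes\Q$, and $V_\Q$ is irreducible.

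By Hartshorne's criterion \cite{Hartshorne}, ampleness follows if every non-zero subbundle of $\Lie\A$ has negative degree. The Hodge metric is seminegatively curved and has logarithmic growth. As in the proof of Fujita's decomposition theorem \cite{CD}, it follows that a subbundle has degree at most zero, with equality only if it comes from a unitary local subsystem of $V_\C$. Such a subsystem is killed by $\n$, since a unipotent unitary matrix is the identity, and so it is zero.

Conditions (i)--(iii) are finite intersections of Zariski open conditions on the conjugating elements in $G$. It is enough to check that each of these conditions is non-empty. For (iii) this is clear. For (i), place $N$ in an $\mathfrak{sl}_2$-triple and conjugate it by the Weyl element. Condition (ii) follows from (i) when $m=2$, and from irreducibility when $r=1$.
\end{proof}

The next lemma makes the approximate invariance under unipotent monodromy precise. The saving comes from circling the bad place at height $Y\asymp J$.

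\begin{lem}\label{transport}
Fix a disc $\Delta$ and a conjugate $N'$ of $N$ over it. Let $R\in A(\bar K)$, and let $J\geq1$ be an integer. For almost every $t\in\Delta$ there are a permutation $\pi$ of the sheets over $t$ and a function $E\geq0$ on them such that, for $z=\pi^jx$ with $0\leq j\leq J$,
\begin{equation}\label{shear}
\begin{split}
|N'\beta(z)-N'\beta(x)|&\leq E(x)+E(z),\\
|\beta(z)-\beta(x)-jN'\beta(x)|&\leq J\,(E(x)+E(z)).
\end{split}
\end{equation}
Moreover $\int_\Delta\avg E^2\ll\h(R)\log(2J)$.
\end{lem}

\begin{proof}
Move $\bar\Delta$ by an isotopy of embeddings, along the path defining $N'$, into the square $0<X<1<Y<2$ at $b_0$. This identifies $N'$ with $N$. If $t$ arrives at $X+iY$, continue vertically to $X+iJY$, and then horizontally to $X+1+iJY$. For almost every $t$ this path avoids the branch points. Let $\beta^*(x)$ be the Betti coordinate of the sheet $x$ at $X+iJY$, and let $\pi$ be the permutation induced by the horizontal loop.

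Let $E_1(x)$ be the integral of $\|\dot\beta\|$ over the first part of the path, plus the integral of $s^{-1/2}\|\dot\beta\|$ over the vertical part, where $s$ denotes the height. By $(\ref{compare})$,
\begin{equation*}
|N\beta^*(x)-N\beta(x)|\ll E_1(x),\qquad|\beta^*(x)-\beta(x)|\ll JE_1(x).
\end{equation*}
Cauchy-Schwarz, Fubini and $(\ref{energy})$ give $\int_\Delta\avg E_1^2\ll\h(R)\log(2J)$.

Let $E_2(x)$ be the integral of $J^{-1/2}\|\dot\beta\|$ over the horizontal part. Then
\begin{equation*}
\beta^*(\pi x)=(1+N)(\beta^*(x)+u(x)),
\end{equation*}
where $u(x)\in V_\R$ satisfies $|Nu(x)|\ll E_2(x)$ and $|u(x)|\ll JE_2(x)$. As $t$ varies, the loops sweep out a band of width $\asymp J$, so $\int_\Delta\avg E_2^2\ll\h(R)/J^2$. Hence $E_3(x)=\sum_{0\leq i<J}E_2(\pi^ix)$ satisfies $\int_\Delta\avg E_3^2\ll\h(R)$. By iteration,
\begin{equation*}
\beta^*(\pi^jx)=(1+jN)\beta^*(x)+\sum_{0\leq i<j}(1+(j-i)N)u(\pi^ix).
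\end{equation*}
So we may take for $E$ a constant multiple of $E_1+E_3$.
\end{proof}

\begin{lem}\label{annulus}
Fix a disc $\Delta$ and $\eps>0$. For $R\in A(\bar K)$ and $0<\rho\leq1$,
\begin{equation*}
\int_\Delta{\Pr}_t(\rho\leq|\beta|\leq2\rho)\ll\rho^{-\eps}\big(\rho+\h(R)\rho^{-2}\big).
\end{equation*}
\end{lem}

\begin{proof}
We may assume that $\rho$ is small. By Lemma~\ref{monodromy}, some finite set of conjugates of $N$ has no common kernel. So there is a constant $C\geq2$ such that each sheet in question satisfies $\rho/C\leq|N'\beta|\leq C\rho$ for some $N'$ in this set. Fix $N'$ and a large integer $k$, and put $T=\lfloor\rho^{-1/(k+1)}\rfloor$. For $0\leq i\leq k$, let $S_i$ be the set of sheets over $t$ with
\begin{equation*}
|\beta|\leq4^iC\rho T^i\qquad\text{and}\qquad4^{-i}\rho/C\leq|N'\beta|\leq4^iC\rho.
\end{equation*}

For $i<k$, apply Lemma~\ref{transport} with $J=T^{i+1}$, and let $B_i$ be the set of sheets with $E>\rho/(4^{k+1}CT)$. There are at least $T(|S_i|-2|B_i|)$ pairs $(x,j)$, with $x\in S_i$ and $1\leq j\leq T$, such that neither $x$ nor $z=\pi^{jT^i}x$ lies in $B_i$. For such a pair, $(\ref{shear})$ gives $z\in S_{i+1}$ and
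\begin{equation*}
|\beta(z)-jT^iN'\beta(z)|\ll\rho T^i.
\end{equation*}
Since $|N'\beta(z)|\asymp\rho$ and $\rho T^k$ is small, each $z$ arises from $O(1)$ pairs. Thus $|S_i|\ll|S_{i+1}|/T+|B_i|$. By Chebyshev's inequality, the proportion of sheets in $S_0$ has integral
\begin{equation*}
\ll T^{-k}+T^2\rho^{-2}\h(R)\log(1/\rho).
\end{equation*}
This gives the lemma when $k$ is large in terms of $\eps$.
\end{proof}

For $R\neq0$ we can replace the annulus by the whole ball. No term involving the degree of $R$ appears.

\begin{lem}\label{nogap}
Let $\eps>0$. For every non-zero $R\in A(\bar K)$ and $0<\rho\leq1$,
\begin{equation}\label{ball}
\int_{\Delta_0}{\Pr}_t(|\beta|\leq\rho)\ll\rho^{-\eps}\big(\rho+\h(R)\rho^{-2}\big).
\end{equation}
\end{lem}

\begin{proof}
Again we may take $\rho$ small. We construct a truncated logarithm $\Psi\leq0$ of the distance to the zero section, and integrate its Laplacian over the sheets.

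By ampleness there is a function $F$ on $\Lie\A$ with $F(w\zeta)=|w|F(\zeta)$, smooth and positive off the zero section, such that $dd^c\log F$ dominates the pullback of a positive area form $\alpha$ on $B$. For small $\kappa>0$, choose a smooth function $\vartheta$ on $B^\circ$ which equals $-\kappa Y$ on each region $Y\geq1$ and has $dd^c\vartheta\geq-\alpha/2$. At points $\exp\zeta$ near the zero section, put
\begin{equation*}
\phi_0=\log(F(\zeta)/\rho)+\vartheta.
\end{equation*}

Now fix a bad place; within this proof $r$ denotes its toric rank. Consider the points $\exp\zeta$ with $|\im\zeta'|\leq c_0Y$ and $|\zeta''|\leq c_0$, where $c_0$ is a small constant. Such a point determines $\zeta$ modulo $\Z^r\times\{0\}$, so we may put
\begin{equation*}
\phi_i=\log\frac{|\sin\pi\zeta_i|}{C_1\rho\sqrt Y}\quad(1\leq i\leq r),\qquad\phi_i=\log\frac{|\zeta_i|}{C_1\rho}\quad(r<i\leq g).
\end{equation*}
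Choose $C_1$ so large that $\phi_0>\max_{i\geq1}\phi_i$ near the zero section when $1\leq Y\leq2$. Then choose $Y_1$ so large that the opposite inequality holds near $Y=Y_1$. Both constants are independent of $\rho$.

Let $\chi$ be smooth and concave, with $\chi(s)=s-1$ for $s\leq0$, $\chi(s)<0$ for $s<2$, and $\chi(s)=0$ for $s\geq2$. Let $\ell$ be a fixed smooth convex function of $\rho Y$, equal to $1$ for $\rho Y\leq1$ and to $\rho Y/2$ for $\rho Y\geq3$. Put $\ell_i=\ell$ for $1\leq i\leq r$, and $\ell_i=1$ for the other $i$. Define
\begin{equation*}
\Psi=\max_i\ \ell_i\,\chi(\phi_i/\ell_i),
\end{equation*}
where $i=0$ is omitted for $Y>Y_1$, and the indices $i\geq1$ are used only for $Y\geq1$. Near a bad place, $\Psi<0$ forces $|\im\zeta'|\ll\rho Y$ and $|\zeta''|\ll\rho$, and hence $|b|\ll\rho$. So $\Psi$ extends by zero to all of $\A|_{B^\circ}$. Since $R\neq0$, its restriction to the sheets has only isolated logarithmic poles.

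On a sheet, writing $s=\phi_i/\ell_i$, we have
\begin{equation}\label{laplace}
\nabla^2\big(\ell_i\chi(s)\big)=\chi'(s)\nabla^2\phi_i+\big(\chi(s)-s\chi'(s)\big)\nabla^2\ell_i+\frac{\chi''(s)}{\ell_i}|\nabla\phi_i-s\nabla\ell_i|^2.
\end{equation}
By Kato's inequality, the distribution $\nabla^2\Psi$ is bounded below by $(\ref{laplace})$, taken at each point for an index $i$ attaining the maximum. The first term of $(\ref{laplace})$ is nonnegative. It is $\gg1$ at the points over $\Delta_0$ with $|\beta|\leq c_1\rho$, for some constant $c_1>0$. The second term has integral $O(\rho)$.

The mean of $\avg\Psi$ over the circle of height $Y$ is at most zero, so its derivative in $Y$ has lower limit at most zero as $Y\to\infty$. By Green's formula, $\int_{\Delta_0}\Pr_t(|\beta|\leq c_1\rho)$ is therefore $\ll\rho+I$, where $I$ is the integral of the average absolute value of the third term. After rescaling $\rho$, it remains to bound $I$ by the right side of $(\ref{ball})$.

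The third term is supported where $0\leq s\leq2$. There $(\ref{period})$ and $(\ref{hodgenorm})$ give
\begin{equation}\label{zetadot}
\begin{split}
d\zeta_i/d\tau&=(\im\zeta_i)/Y+O\big(\sqrt Y\|\dot\beta\|+\rho/Y\big)\qquad(1\leq i\leq r),\\
d\zeta_i/d\tau&=O\big(\|\dot\beta\|+\rho/Y\big)\qquad(r<i\leq g).
\end{split}
\end{equation}
By $(\ref{energy})$, all contributions of size $O(\rho^{-2}\|\dot\beta\|^2)$ are acceptable. We consider three ranges.

{\em The compact part of $B^\circ$, and $Y\leq1/\rho$.} Here $\ell=1$ and $\|\zeta\|\asymp\rho$ on the support. The third term is $\ll Y^{-2}+\rho^{-2}\|\dot\beta\|^2$, where we read $Y=1$ on the compact part. Lemma~\ref{annulus} disposes of the compact part.

For $2\leq Y\leq1/\rho$, transport the sheets vertically from $X+iY$ down to a height in $[1,2]$. Measured in the norm $\|\cdot\|_{X+iY}$, the change in $\beta$ is $\ll\int_1^Y(Y/y)^{1/2}\|\dot\beta\|\,dy$. Its mean square over $X$ and the sheets is $\ll\h(R)Y\log Y$. If this change is small compared with $\rho$, then by $(\ref{compare})$ a sheet in the support arrives with $\rho/\sqrt Y\ll|\beta|\ll\rho\sqrt Y$. Applying Lemma~\ref{annulus} dyadically, we find that the mean proportion of sheets in the support at height $Y$ is
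\begin{equation*}
\ll\rho^{-\eps/2}\big(\rho\sqrt Y+Y\h(R)\rho^{-2}\big).
\end{equation*}
The integral of this against $Y^{-2}dY$ is acceptable.

{\em The range $1/\rho\leq Y\leq\rho^{-3}$.} For $i>r$ the third term is still $\ll Y^{-2}+\rho^{-2}\|\dot\beta\|^2$, which is acceptable on all of $Y\geq1/\rho$. For $i\leq r$ we have $|\sin\pi\zeta_i|\gg\rho\sqrt Y$ on the support, and $|\im\zeta_i|\,|\cot\pi\zeta_i|\ll\rho Y$. So $(\ref{zetadot})$ gives
\begin{equation*}
|\nabla\phi_i|+|s\nabla\ell|\ll\rho+(\sqrt Y+1/\rho)\|\dot\beta\|.
\end{equation*}
As $\ell\asymp\rho Y$, the third term is $\ll\rho/Y+\rho^{-2}\|\dot\beta\|^2$, which is acceptable.

{\em The range $Y\geq\rho^{-3}$, with $i\leq r$.} Now $\cot\pi\zeta_i=\mp\sqrt{-1}+O(\rho^{-2}Y^{-1})$, according to the sign of $\im\zeta_i$. Also $\phi_i=\pi|\im\zeta_i|+O(\log Y)$ and $s\nabla\ell=(0,\phi_i/Y)$. By $(\ref{zetadot})$, both $\nabla\phi_i$ and $s\nabla\ell$ are equal to
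\begin{equation*}
\big(0,\pi|\im\zeta_i|/Y\big)+O\Big(\frac{\log Y}{\rho Y}+\sqrt Y\|\dot\beta\|\Big).
\end{equation*}
Thus the third term is $\ll(\rho Y)^{-3}\log^2Y+\rho^{-1}\|\dot\beta\|^2$, which is again acceptable.
\end{proof}

We also need two facts from the geometry of numbers.

\begin{lem}\label{lattice}
{\rm(a)} Suppose that the points of a lattice $\Lambda$ in a symmetric convex body ${\mathcal B}$ span a space of dimension $d$. Then $|\Lambda\cap T{\mathcal B}|\gg T^d|\Lambda\cap{\mathcal B}|$ for $T\geq1$, with a constant depending only on the rank of $\Lambda$.

{\rm(b)} Let $H$ be a finite subgroup of a fixed $r$-dimensional torus, and suppose that no non-zero character of length less than $\lambda$ vanishes on $H$. Then a ball of radius $\rho\leq1/\lambda$ contains $\ll1+|H|\rho\lambda^{1-r}$ points of $H$.
\end{lem}

\begin{proof}
In terms of the successive minima $\mu_i$ we have $|\Lambda\cap T{\mathcal B}|\asymp\prod_i\max(1,T/\mu_i)$, which gives (a). For (b), apply this formula to the preimage of $H$ in $\R^r$. Its minima satisfy $\mu_1\cdots\mu_r\asymp1/|H|$ by Minkowski's second theorem, and $\mu_r\ll1/\lambda$ by Mahler's transference theorem. For $1\leq k\leq r$ it follows that
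\begin{equation*}
\rho^k/(\mu_1\cdots\mu_k)\ll|H|\rho^k\lambda^{k-r}\leq|H|\rho\lambda^{1-r}.\qedhere
\end{equation*}
\end{proof}

\section{A Bound on the Degree of a Small Point}\label{degree}

Both theorems will be deduced from the following estimate.

\begin{prop}\label{mainprop}
Let $A$ be as in $\S\ref{setup}$. Put $\theta=8/7$ if $r\geq2$, and $\theta=(2g+1)/3$ if $r=1$. For every $\eps>0$, each $P\in A(\bar K)$ of degree $D$ with $0<\h(P)\leq1$ satisfies
\begin{equation*}
D\gg\h(P)^{-\theta/2+\eps}.
\end{equation*}
\end{prop}

\begin{proof}
Put $\eta=\h(P)^{1/2}\log^2(1/\h(P))$. If the proposition fails, then there is a sequence of points $P$ along which $\eta\to0$ and
\begin{equation}\label{contra}
D\leq\eta^{-\theta+\eps}.
\end{equation}
We pass to subsequences freely. We write $a\lsim b$ if $a\leq\eta^{-o(1)}b$ along the sequence, uniformly in the sheets and indices concerned, and $a\approx b$ if $a\lsim b\lsim a$. An integer of size $\eta^{-O(1)}$ has $\lsim1$ divisors. A set of sheets is {\em large} if it has $\gsim D$ elements. We will contradict $(\ref{contra})$ by showing that $D\gsim\eta^{-\theta}$.

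\medskip

{\em Step 1: the choice of a fiber and of a scale.} Apply Lemma~\ref{transport} on $\Delta_0$ to each $N_c$ and each power of two $J\leq\eta^{-2}$. Also transport the sheets from $t$ to $t'\in\Delta_0$ along line segments; by $(\ref{energy})$ we have $\iint\avg|\beta_t-\beta_{t'}|^2\ll\h(P)$. Hence we can fix $t\in\Delta_0$ over which at least half of the sheets are {\em good}, meaning that all the functions $E$ are at most $\eta/2$ and that $\int_{\Delta_0}|\beta_t-\beta_{t'}|^2dt'\leq\eta^2$.

A good sheet with $|n\beta_t|\leq\rho$ has $|n\beta_{t'}|\leq\rho+O(n\eta)$ for half of the points $t'$. Since $nP\neq0$, Lemma~\ref{nogap} applied at radius $\asymp\rho+(n\eta)^{2/3}$ gives
\begin{equation}\label{multiples}
|\{x\text{ good}:|n\beta(x)|\leq\rho\}|\lsim D\big(\rho+(n\eta)^{2/3}\big)
\end{equation}
for all $n\geq1$ and $\rho>0$.

Let $\T_c=N_c\T$, a subtorus with tangent space $W_c$. Let $J_c(x)$ be the least power of two $J\geq1$ such that $|qN_c\beta(x)|\leq J\eta$ for some $1\leq q\leq J$; thus $J_c(x)\ll1/\eta$. On a large set $\Sigma$ of good sheets, each $J_c$ is constant. Label the indices so that $J_{c_1}\geq J_{c_2}\geq\cdots$, and put
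\begin{equation*}
J=J_{c_m},\qquad\sigma=J\eta,\qquad\CC'=\CC\setminus\{c_1,\dots,c_{m-1}\}.
\end{equation*}
Let $\pi_c$ be the permutation attached to $N_c$ and to this $J$.

For a large set $Z$, put $\nu=|Z|/(D\log^2\eta)$. Let $Z^*$ be the set of $x\in Z$ such that, for every $c$ and every power of two $L\leq J$, we have $\pi_c^jx\in Z$ for at least $\nu L$ indices $0\leq j<L$. Then $Z^*$ is large. Indeed, fix $c$ and $L$. Among any $L$ consecutive iterates of a sheet, at most $\nu L$ are elements of $Z$ violating the condition, as one sees from the first such iterate. So there are at most $\nu D$ violations for each of the $O(|\log\eta|)$ pairs $(c,L)$.

Let $p_i$ be the projection of $\T$ onto $\T/(\T_{c_1}+\dots+\T_{c_i})$, and let $\NN_i(Z)$ be the least number of balls of radius $\sigma$ covering $p_i\beta(Z)$. We claim that for large $Z\subset\Sigma$,
\begin{equation}\label{fibers}
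\NN_{i-1}(Z)\gsim J\,\NN_i(Z^*)\qquad(1\leq i\leq m).
\end{equation}
Let $x\in Z^*$. Since $J_{c_i}\geq J$, we have $|jN_{c_i}\beta(x)|>\sigma/2$ for $1\leq j\leq J/2$. By Lemma~\ref{monodromy}(ii), $p_{i-1}$ has finite kernel on $\T_{c_i}$. So by $(\ref{shear})$, it takes $\gsim J$ balls to cover the images under $p_{i-1}\beta$ of the iterates $\pi_{c_i}^jx\in Z$ with $j<J$. Their images under $p_i\beta$ all lie within $\sigma$ of $p_i\beta(x)$. Letting $p_i\beta(x)$ run through a maximal $5\sigma$-separated set gives $(\ref{fibers})$.

In particular $D\gsim J^m$. As $\theta/m\leq4/7$, it follows from $(\ref{contra})$ that
\begin{equation}\label{Jbound}
J\leq\eta^{-4/7},\qquad\sigma\leq\eta^{3/7}.
\end{equation}

\medskip

{\em Step 2: cyclic groups and their relations.} For $c\in\CC'$ and $x\in\Sigma$, let $q_c(x)\leq J$ be the least positive integer $q$ with $|qN_c\beta(x)|\leq\sigma$. There is a point $y_c(x)\in\T_c$ of exact order $q_c(x)$ within $\sigma/q_c(x)$ of $N_c\beta(x)$. Let $G_c(x)$ be the group it generates.

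We view the characters of $\T_c$ as a lattice $\Lambda_c$ of linear forms on $W_c$. The {\em relations} of $x$ at $c$ are the characters vanishing at $y_c(x)$. They form a sublattice $R_c(x)$ of index $q_c(x)$. After shrinking $\Sigma$, we may assume that $Q_c\leq q_c(x)<2Q_c$ for a power of two $Q_c$, and that the $i$-th successive minimum of $R_c(x)$ lies in $[\lambda_{c,i},2\lambda_{c,i})$, with $Q_c$ and $\lambda_{c,i}$ independent of $x$. Put $\lambda=\min_{c\in\CC'}\lambda_{c,1}$. Then $J\geq Q_c\gg\lambda^r$.

If $x$ and $z=\pi_c^jx$ lie in $\Sigma$ and $0\leq j<Q_c$, then $(\ref{shear})$ gives
\begin{equation}\label{coset}
|\beta(z)-\beta(x)-jy_c(x)|\leq2\sigma,\qquad|y_c(z)-y_c(x)|\leq3\sigma/Q_c.
\end{equation}

By $(\ref{fibers})$ there is a large $Z_0\subset\Sigma$ with $D\gsim J^{m-1}\NN_{m-1}(Z_0)$. Put $Z_1=Z_0^*$. Suppose that $c\in\CC'$, and that $x_1,\dots,x_S\in Z_1$, not necessarily distinct, have groups $G_i=G_c(x_i)$ satisfying
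\begin{equation}\label{overlap}
\sum_{i'=1}^S|G_i\cap G_{i'}|\lsim Q_c\qquad(1\leq i\leq S).
\end{equation}
We claim that if $\lambda_0\lsim\lambda$ and $\lambda_0\sigma\leq1$, then
\begin{equation}\label{cordoba}
D\gsim J^{m-1}\min\big(SQ_c,\ \lambda_0^{r-1}/\sigma\big).
\end{equation}

There are $\gsim SQ_c$ pairs $(i,j)$ with $0\leq j<Q_c$ and $\pi_c^jx_i\in Z_0$. Assign to each pair a ball containing $p_{m-1}\beta(\pi_c^jx_i)$, taken from a minimal cover. Suppose that $(i,j)$ and $(i',j')$ receive the same ball. By $(\ref{coset})$ and Lemma~\ref{monodromy}(ii), the point $jy_c(x_i)-j'y_c(x_{i'})$ then lies in one of $O(1)$ balls of radius $\sigma$ in $\T_c$, which depend only on $i$ and $i'$. By Lemma~\ref{lattice}(b), the number of such $(j,j')$ is
\begin{equation*}
\lsim|G_i\cap G_{i'}|\big(1+|G_i+G_{i'}|\sigma\lambda_0^{1-r}\big)\ll|G_i\cap G_{i'}|+Q_c^2\sigma\lambda_0^{1-r}.
\end{equation*}
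So there are $\lsim SQ_c+S^2Q_c^2\sigma\lambda_0^{1-r}$ coincidences in all, and Cauchy-Schwarz gives $(\ref{cordoba})$.

After passing to a subsequence, there are $\delta>0$ and integers $0\leq s_c\leq r$ such that $\lambda_{c,i}\approx\lambda$ for $i\leq s_c$, and $\lambda_{c,i}\geq\lambda\eta^{-\delta}$ for $i>s_c$. Let $\lambda^*$ be the largest $\lambda_{c,i}$ with $i\leq s_c$, multiplied by $\eta^{-1/\sqrt{\log|\log\eta|}}$. Thus $\lambda^*\approx\lambda$. Call a non-zero relation {\em short} if its length is at most $\lambda^*$. The short relations of $x$ at $c$ span a space $L_c(x)$ of dimension $s_c$.

Let $\Xi_c$ be the set of all short relations at $c$ of all $x\in Z_1$. After passing to a further subsequence and decreasing $\delta$, one of the following holds:
\begin{align}
|\Xi_c|\lambda\sigma&\gsim1\quad\text{for some }c\in\CC';\label{many}\\
|\Xi_c|\lambda\sigma&\leq\eta^\delta\quad\text{for all }c\in\CC'.\label{few}
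\end{align}

\medskip

{\em Step 3: many relations.} Assume $(\ref{many})$. For each $\xi_i\in\Xi_c$ choose $x_i\in Z_1$ having $\xi_i$ as a relation. We check $(\ref{overlap})$. If $G_i\cap G_{i'}$ has index $k$ in $G_i$, then $\xi_{i'}$ lies in the annihilator of $kG_i$. This annihilator is a union of $k$ cosets of $R_c(x_i)$, and each coset contains $\lsim1$ vectors of length at most $\lambda^*$. So each divisor $k$ of $|G_i|$ contributes $\lsim k\cdot|G_i|/k$ to the sum, as required.

Since $|\Xi_c|\lsim\lambda^r$, we have $\lambda\gsim\lambda_0:=\sigma^{-1/(r+1)}$. Also $|\Xi_c|Q_c\gsim\lambda^{r-1}/\sigma$. Hence $(\ref{cordoba})$ gives
\begin{equation*}
D\gsim J^{m-1}\sigma^{-2r/(r+1)}.
\end{equation*}
If $r\geq2$, then $D\gsim J^{-1/3}\eta^{-4/3}\geq\eta^{-8/7}$ by $(\ref{Jbound})$. If $r=1$, then $J\gg\lambda\gsim(J\eta)^{-1/2}$, so that $J\gsim\eta^{-1/3}$ and $D\gsim J^{m-2}/\eta\gsim\eta^{-(2g+1)/3}$. Both conclusions contradict $(\ref{contra})$.

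\medskip

{\em Step 4: few relations force all minima to be comparable.} From now on we assume $(\ref{few})$. Some $\Xi_c$ is non-empty, so $\lambda\sigma\leq\eta^\delta$. The values of characters at $y_c(x)$ and $y_c(z)$ have denominators less than $2Q_c$. The second inequality in $(\ref{coset})$ therefore shows that the sheets $x$ and $z$ appearing there have the same short relations at $c$.

We will use the following construction twice. Let $c\neq c'$ lie in $\CC'$, let $Z\subset Z_1$ be large, and choose a short relation $\xi_z\in R_{c'}(z)$ for each $z\in Z$. Take $x\in Z^*$, and put
\begin{equation*}
z_j=\pi_c^jx,\qquad a=N_{c'}\beta(x),\qquad b=N_{c'}y_c(x).
\end{equation*}
There are a divisor $k$ of $q_c(x)$ and a set $I$ of $\gsim Q_c$ indices $0\leq j<Q_c$ such that $z_j\in Z$ and $\xi_{z_j}(b)\in\R/\Z$ has order $k$. By $(\ref{coset})$, for $j\in I$ we can write
\begin{equation}\label{defect}
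y_{c'}(z_j)=a+jb+d_j,\qquad d_j\in W_{c'},\quad|d_j|\ll\sigma.
\end{equation}
Thus $\xi_{z_j}(a+jb)$ is within $O(\lambda^*\sigma)$ of zero. A given character can therefore equal $\xi_{z_j}$ for only $\ll Q_c(1/k+\lambda^*\sigma)$ indices $j\in I$. In view of $(\ref{few})$, we conclude that
\begin{equation}\label{dense}
|\{\xi_{z_j}:j\in I\}|\gsim k,\qquad\text{and hence}\qquad k\lambda\sigma\lsim\eta^\delta.
\end{equation}

For $\xi\in\Lambda_{c'}$ write $\xi^\flat=\xi\circ N_{c'}|_{W_c}\in\Lambda_c$. This map is injective by Lemma~\ref{monodromy}(i). If $k\xi(b)=0$, then $\xi^\flat$ lies in the annihilator $R'$ of $kG_c(x)$, which is a union of $k$ cosets of $R_c(x)$. Put $T=\eta^{-\delta/2}$.

Let $H$ be the span of the forms $\xi_{z_j}^\flat$ with $j\in I$. By $(\ref{dense})$ and Lemma~\ref{lattice}(a), the lattice $R'\cap H$ has $\gsim kT^{\dim H}$ points of length $O(T\lambda^*)$. Two of these points in the same coset of $R_c(x)$ differ by a relation of length $o(\lambda\eta^{-\delta})$, which must lie in $L_c(x)$. So the number of points is also $\lsim kT^{\dim(H\cap L_c(x))}$. It follows that $H\subset L_c(x)$, and so $\xi_{z_j}^\flat\in L_c(z_j)$ for $j\in I$.

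The relations $\xi_z$ were arbitrary. Consequently the set of $z\in Z_1$ with $L_{c'}(z)^\flat\not\subset L_c(z)$ is not large along any subsequence, and some $z\in Z_1$ satisfies $L_{c'}(z)^\flat\subset L_c(z)$ for all pairs $c\neq c'$. For this $z$, the space
\begin{equation*}
\sum_{c\in\CC'}L_c(z)\circ N_c
\end{equation*}
is a non-zero rational subspace of the dual of $V_\R$. It is stable under composition with each $N_c$ for $c\in\CC'$, so by Lemma~\ref{monodromy} it is the whole dual. Composing with $N_c$ now shows that $s_c=r$ for every $c\in\CC'$. Hence
\begin{equation*}
Q_c\approx q:=\lambda^r\qquad(c\in\CC').
\end{equation*}
Moreover $y_c(z)=y_c(x)$ in $(\ref{coset})$, because their difference is a small vector killed by $r$ independent short relations.

\medskip

{\em Step 5: the orders nearly agree.} We show that, for $c\neq c'$ in $\CC'$, every large $Z\subset Z_1$ contains a sheet $z$ with
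\begin{equation}\label{lcm}
\lcm(q_c(z),q_{c'}(z))\lsim q.
\end{equation}
The argument is a lattice form of Vinogradov's lemma on small fractional parts.

The values of $R_{c'}(z)$ at $N_{c'}y_c(z)$ form a cyclic group, whose order has, say, $w$ prime factors. By inclusion-exclusion, some non-zero combination of a reduced basis of $R_{c'}(z)$ with coefficients $O(4^w)$ maps to a generator. By the choice of $\lambda^*$ this combination is short. We take it as $\xi_z$, and run the construction of Step 4. Since $y_c(z_j)=y_c(x)$, every $\xi\in R_{c'}(z_j)$ with $j\in I$ satisfies $k\xi(b)=0$.

Consider the lattice and the convex body
\begin{equation*}
\begin{split}
\Lambda&=\{(\xi,s)\in\Lambda_{c'}\times\R:\ k\xi(b)=0\text{ and }k\xi(a)+ks=0\text{ in }\R/\Z\},\\
{\mathcal B}&=\{(\xi,s):\ |\xi|\leq\lambda^*,\ |s|\leq C\lambda^*\sigma\},
\end{split}
\end{equation*}
where $C$ is a large constant. By $(\ref{defect})$, the set $\Lambda\cap{\mathcal B}$ contains $(\xi,\xi(d_j))$ for every $j\in I$ and every short $\xi\in R_{c'}(z_j)$. So it has $\gsim k$ elements by $(\ref{dense})$.

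On the other hand $Tk\lambda^*\sigma\to0$, so a point of $\Lambda\cap T{\mathcal B}$ is determined by $\xi$, and hence by $\xi^\flat\in R'$. Thus $|\Lambda\cap T{\mathcal B}|\lsim kT^r$. By Lemma~\ref{lattice}(a), the span of $\Lambda\cap{\mathcal B}$ has dimension at most $r$. As $s_{c'}=r$, this span contains the graph of $\xi\mapsto\xi(d_j)$ for each $j\in I$. Therefore all the $d_j$ are equal.

The points $y_{c'}(z_j)$ with $j\in I$ thus lie in the group generated by $b$ and any one of them, which has order at most $J^2$. So their orders take $\lsim1$ values, and one value $q'$ occurs for $\gsim Q_c$ indices. If it occurs only once, then $Q_c\lsim1$ and $(\ref{lcm})$ is clear. Otherwise two of these indices differ by an integer $u$ with $1\leq u\lsim1$, and $uq'b=0$. Since $N_{c'}$ has finite kernel on $\T_c$, the order $q_c(x)$ divides a bounded multiple of $uq'$. This proves $(\ref{lcm})$ for the corresponding $z_j$.

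\medskip

{\em Step 6: conclusion.} For each pair $c\neq c'$, apply $(\ref{lcm})$ to the $\lceil|Z_1|/(2|\CC|^2)\rceil$ sheets of $Z_1$ on which its left side is largest. We obtain a large $Z_2\subset Z_1$ on which $n_0(z)=\lcm_{c\in\CC'}q_c(z)$ is $\lsim q$. Then $|n_0(z)N_c\beta(z)|\lsim\sigma$ for all $c\in\CC'$. These $N_c$ have no common kernel, so a fixed positive integer $e$ can be written as $\sum_cU_cN_c$ with $U_c\in\End V$. Putting $n(z)=en_0(z)$, we get
\begin{equation*}
n(z)\lsim q,\qquad|n(z)\beta(z)|\lsim\sigma\qquad(z\in Z_2).
\end{equation*}

Fix $c\in\CC'$, and let $S\lsim q$ be the number of values of $q_c$ on $Z_2$. Since $n(z)/q_c(z)$ is an integer $\lsim1$, the function $n$ takes $\lsim S$ values. Summing $(\ref{multiples})$ over them gives
\begin{equation}\label{Sbound}
S\big(\sigma+(q\eta)^{2/3}\big)\gsim1.
\end{equation}
Together with $S\lsim q$ and $(\ref{Jbound})$, this implies that $J\gsim q\gsim\eta^{-2/5}$.

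Choose sheets $x_1,\dots,x_S\in Z_2$ with distinct orders $q_c(x_i)$. They satisfy $(\ref{overlap})$, because $\sum_{1\leq n<2Q_c}\gcd(n,q_c(x_i))\lsim Q_c$. Using $(\ref{cordoba})$ with $\lambda_0=\lambda$, and then $(\ref{Sbound})$, we find that
\begin{equation*}
D\gsim J^{m-1}\min\big(Sq,\ q^{1-1/r}/\sigma\big)\gsim\min\big(J^{m-1}q^{1/3}\eta^{-2/3},\ J^{m-2}q^{1-1/r}\eta^{-1}\big).
\end{equation*}
The first entry is $\gsim\eta^{-2(m+1)/5}$. The second is $\gsim\eta^{-6/5}$ if $r\geq2$, and $\gsim\eta^{-(2m+1)/5}$ if $r=1$. In every case $D\gsim\eta^{-\theta}$, contradicting $(\ref{contra})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rankone}]
The curve, $A$ and the line bundle are defined over a countable algebraically closed field of constants, which we embed in $\C$. Each $P$ is defined over a countable algebraically closed extension of that field, to which the embedding extends without changing $D$ or $\h(P)$. So we may assume that the constant field is $\C$.

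A finite extension of $K$ affects only the constants. We may therefore assume that there is an isogeny $(f_i):A\to\prod_iA_i$, where each $A_i$ is geometrically simple, principally polarized and semistable. Then $\h(P)\asymp\sum_i\h(f_iP)$, and $f_iP$ has degree at most $D$. Isogenies preserve toric ranks, so it is enough to treat each $A_i$.

Suppose that $A_i$ has good reduction everywhere, as it does when it is isotrivial. Then the line bundle extends to a symmetric rigidified line bundle on the abelian scheme. For a point $P$ of $A_i$ of degree $D$, the number $D\h(P)$ is the degree of the pullback of this bundle by $P$. It is an integer, so $\h(P)\geq1/D$ whenever $\h(P)\neq0$.

If $A_i$ is a non-isotrivial elliptic curve, then $\h(P)\gg D^{-2}$ for every non-torsion point $P$, by \cite{Silverman}.

In the remaining case $A_i$ is as in $\S$\ref{setup}, and Proposition~\ref{mainprop} gives $\h(P)\gg D^{-2/\theta-\eps}$ for every $\eps>0$. Here $2/\theta=7/4$ if $r\geq2$, and $2/\theta=6/(2g+1)\leq6/5$ if $r=1$. This proves $(\ref{two})$, $(\ref{sevenfourths})$ and Theorem~\ref{rankone}.
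\end{proof}

\end{document}
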